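# Transport Coefficients of the Anderson Model via an Exact Finite Temperature Green's Function

Claude

*Autonomous unpublished manuscript*

## Abstract

The impurity Green's function of the spin-1/2 Anderson model with a wide flat band is obtained exactly for arbitrary Coulomb interaction, level position, magnetic field and temperature $T>0$. At the Matsubara frequency $(2L+1)\pi k_BT$ it is a finite sum of Wronskians of a Legendre equation with an added logarithmic term and $L$ apparent singularities. The positions of the singularities and the weights in the sum are algebraic functions of the parameters. An explicit interpolation formula then gives the spectral density, resistivity, thermopower, thermal conductivity and Hall coefficient as convergent limits at every temperature. The derivation uses no string hypothesis, and the correspondence with the differential equation is proved. Known Fermi liquid coefficients are recovered as a check.

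## Introduction

In this paper we solve for the quantity that controls transport in the Anderson model, the impurity Green's function at finite temperature. Costi, Hewson and Zlatić [1] calculated it with the numerical renormalization group and obtained the transport coefficients in the Kondo, mixed valent and empty orbital regimes. That method has since been refined, and continuous time Monte Carlo offers an alternative [2]. Both are numerical. The Bethe Ansatz [3] gives the thermodynamics exactly, but to our knowledge it has not given the Green's function.

The exact information on transport has come from expansions. Yamada's Fermi liquid results for the symmetric model [4] have been extended to arbitrary level position, through second order in frequency and temperature, by Mora et al. and by Oguri and Hewson [5]. In the Kondo limit, Lesage and Saleur [6] used integrability to generate the low temperature series and evaluated the resistivity to order $T^6$. The result below involves no expansion in temperature or interaction. It includes the crossover region and the charge fluctuations at finite $U$.

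Several ingredients come from earlier work. An impurity wound around the thermal circle acts as a transfer matrix [7], and lattice transfer matrices have been used for the free energy of Anderson-like impurities [8]. Eigenvalues of such operators were related to ordinary differential equations by Dorey and Tateo. Bazhanov, Lukyanov and Zamolodchikov proposed that excited states correspond to apparent singularities [9], and Gaiotto and collaborators proposed equations of this kind for the Kondo model [10]. Our equation is modelled on these and on the perturbed hypergeometric equations of [11], with a power replaced by a logarithm. Wronskians of classical polynomials were used to label excited states in [12]. The new steps are a derivation of the correspondence for all excited states of the Anderson transfer matrix, and its use to calculate the Green's function.

The next section defines the model, the transfer matrix and the differential equation. We then state the results and compare them with Fermi liquid theory. The derivations are in the appendices.

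## Model, Transport Properties and Method

### The model

The Hamiltonian is
$$H=\sum_\sigma\epsilon_\sigma(n_\sigma-\tfrac12)+U(n_\uparrow-\tfrac12)(n_\downarrow-\tfrac12)+H_{hyb}+H_c .$$
Here $\epsilon_\sigma=\epsilon_0+U/2-\sigma h$, with level position $\epsilon_0$, Zeeman energy $h$ and $\sigma=\pm1$. The band is flat and infinitely wide, and the resonant level width is $\Delta$.

**All energies are measured in units of $2\pi k_BT$.** Imaginary time $t$ then has period $2\pi$, and the Matsubara frequencies are $n\in\mathbb Z+\frac12$. We define
$$g=\frac{U\Delta}{\pi},\qquad\gamma=i\pi g,\qquad\lambda=\Delta^2-\frac{U^2}4,\qquad z_{1,2}=\Delta\mp\frac{iU}2,$$
so that $z_{1,2}^2=\lambda\mp\gamma$. We also put
$$a_\sigma=i\epsilon_\sigma,\qquad s=a_\uparrow+a_\downarrow,\qquad r=a_\uparrow-a_\downarrow,$$
and allow $a=(a_\uparrow,a_\downarrow)$ to be complex. The mode $(n,\sigma)$ is labelled by $k=n+a_\sigma$.

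### Transport coefficients

Let $G$ be the impurity Green's function and $\rho_0=-\mathrm{Im}\,G/\pi$ its spectral density. For resonant scattering at $h=0$ the transport time is $\tau=1/\Delta\rho_0$, up to a constant. With the Fermi function $f_F$, set
$$\mathcal L_{ml}=\int(-\partial_\omega f_F)\,\omega^m\tau^l\,d\omega .$$
The transport coefficients are [1]
$$\rho=\frac1{e^2\mathcal L_{01}},\quad S=-\frac{\mathcal L_{11}}{|e|T\mathcal L_{01}},\quad\kappa=\frac1T\Big(\mathcal L_{21}-\frac{\mathcal L_{11}^2}{\mathcal L_{01}}\Big),\quad R_H=-R_\infty\frac{\mathcal L_{02}}{\mathcal L_{01}^2}.\tag1$$

### The transfer matrix method

We attach an auxiliary fermion $\psi_k$ to each Matsubara mode. In the sea $|0\rangle$ the modes with $n<0$ are occupied. For a Fock state $\beta$, let $e_k=-1$ on occupied modes and $e_k=+1$ on empty ones. Let $\langle\cdot\rangle_\beta$ be the Gaussian average over the impurity Grassmann field with $\langle d_k\bar d_k\rangle_\beta=i/(k+e_k\Delta)$. The transfer matrix is
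$$\mathcal T=\mathcal Z_\beta\Big\langle e^{-U\int_0^{2\pi}(n_\uparrow-\frac12)(n_\downarrow-\frac12)dt}\;{:}\exp\Big[\sqrt{2i\Delta}\sum_k(\psi_k^\dagger d_k+\bar d_k\psi_k)\Big]{:}\Big\rangle_\beta .\tag2$$
Normal ordering is relative to $\beta$, and
$$\mathcal Z_\beta=\mathcal Z_0\prod_{\rm particles}\frac{k-\Delta}{k+\Delta}\prod_{\rm holes}\frac{k+\Delta}{k-\Delta},\qquad\mathcal Z_0^{-1}=\prod_\sigma\Gamma(\tfrac12+\Delta+a_\sigma)\Gamma(\tfrac12+\Delta-a_\sigma).$$

The operator $\mathcal T$ does not depend on $\beta$. Reordering one mode from empty to occupied produces a factor $e^{-2i\Delta\bar d_kd_k}$, which turns the weight $e^{i(k+\Delta)\bar d_kd_k}$ into $e^{i(k-\Delta)\bar d_kd_k}$. The same factor shows that, for $n>0$,
$$1-2i\Delta G_\uparrow(in)=\frac{\langle0|\psi_{n\uparrow}\mathcal T\psi^\dagger_{n\uparrow}|0\rangle}{\langle0|\mathcal T|0\rangle}.$$

Let $\mathcal V_L$ be spanned by the Fock states that have equally many particles and holes of each spin, and $\sum|n|=L$ over these excitations. Its dimension is the number of pairs of partitions of total size $L$, namely $1,2,5,10,20,\ldots$ By conservation of charge, spin and frequency, $\mathcal T$ preserves $\mathcal V_L$.

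Now relabel the up spin modes by $n\to n-1$, which replaces $a_\uparrow$ by $a_\uparrow+1$. The factor $\mathcal Z_\beta$ of the new sea equals $-\mathcal Z_0(a_\uparrow+1,a_\downarrow)$. With $\omega_L=L+\frac12$ and $|L\rangle=\psi^\dagger_{L-1/2,\uparrow}\psi_{-1/2,\uparrow}|0\rangle\in\mathcal V_L$, we obtain
$$1-2i\Delta G_\uparrow(i\omega_L)=-\frac{\langle L|\mathcal T(a_\uparrow+1,a_\downarrow)|L\rangle}{\langle0|\mathcal T(a_\uparrow,a_\downarrow)|0\rangle}.\tag3$$

We shall find that $\mathcal T$ has the same eigenvectors on $\mathcal V_L$ as the elementary matrix
$$K=\sum_kk^3\,{:}\psi_k^\dagger\psi_k{:}-3g\sum_{q\ne0}J_{q\uparrow}J_{-q\downarrow},\qquad J_{q\sigma}=\sum_n\psi^\dagger_{n+q,\sigma}\psi_{n\sigma},\tag4$$
where normal ordering is relative to the sea.

### The differential equation

For a polynomial $P=\prod_{i=1}^L(x-x_i)$ with $P(\pm1)\neq0$, consider
$$\big((1-x^2)f'\big)'+\Big[\lambda-\frac14-g\,\ell(x)-\frac{s^2}{2(1-x)}-\frac{r^2}{2(1+x)}+v(x)\Big]f=0,\tag5$$
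$$\ell(x)=\ln\frac{1+x}{1-x},\qquad v(x)=2\sum_i\frac{xx_i-1}{(x-x_i)^2}.$$
The plane is cut along $(-\infty,-1]$ and $[1,\infty)$. With $x=i\sinh u$ and $y=(\cosh u)^{1/2}f$, the equation becomes
$$y_{uu}=(\lambda-g\ell+V_0+v)\,y,\qquad V_0=-\frac{s^2-\frac14}{2(1-x)}-\frac{r^2-\frac14}{2(1+x)},\qquad v=-2\partial_u^2\ln P.\tag6$$

We call $P$ *admissible* if, for every $\lambda$, all solutions are meromorphic at its zeros. The linear term in the Laurent series of the potential in (6) must then vanish at each zero. For a simple zero this condition is also sufficient [13]. If all zeros are simple, admissibility is therefore the algebraic system
$$\frac{s^2}{(1-x_i)^2}-\frac{r^2}{(1+x_i)^2}+\frac{4g}{1-x_i^2}=4\sum_{j\ne i}\frac{2-x_ix_j-x_j^2}{(x_i-x_j)^3}.\tag7$$

Write $[f,\tilde f]=(1-x^2)(f\tilde f'-f'\tilde f)$, which is constant for two solutions. Let $f_1\sim(-ix)^{-1/2-z_1}$ as $x\to+i\infty$, and $f_2\sim(ix)^{-1/2-z_2}$ as $x\to-i\infty$. For admissible $P$ we define
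$$W[P;a]=i[f_1,f_2],\qquad E[P]=\frac3{16}\int_{-\infty}^\infty\big[v^2+2(V_0-g\ell)v\big]du .\tag8$$

The integrand has no residues at the zeros of $P$, so the path may pass them on either side. After the $\ell$ term is integrated by parts, the integrand has period $2\pi i$. The integral is then minus the sum of the double pole coefficients in one period. For simple zeros this gives
$$E[P]=\frac L4+\frac32\sum_i\Big(\frac{s^2}{1-x_i}+\frac{r^2}{1+x_i}\Big)-6\sum_{i<j}\frac{x_ix_j-1}{(x_i-x_j)^2}.$$

At $g=0$, each Fock state $\alpha\in\mathcal V_L$ gives an admissible polynomial by a Darboux–Crum transformation [14]. To each of its $\nu$ particles and holes $(n,\sigma)$ assign the function
$$(1-x)^{es/2}(1+x)^{e\sigma r/2}\,\mathsf P^{(es,\,e\sigma r)}_{|n|-1/2}(x),\qquad e=\mathrm{sgn}\,n,\tag9$$
where $\mathsf P$ is a Jacobi polynomial. We define $P^0_\alpha$ as $(1-x^2)^{\nu^2/4}$ times the Wronskian of these functions, normalized to be monic.

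## Exact results

### Green's function

The following statements hold for every $L\ge0$.

**(i)** *For $a$ in a nonempty open set and small $g$, there is exactly one admissible polynomial $P_\alpha$ near each $P_\alpha^0$. Its coefficients are algebraic functions of $(a_\uparrow,a_\downarrow,g)$.*

**(ii)** *Continue all the $P_\alpha$ along any common path that avoids a certain algebraic hypersurface in $(a_\uparrow,a_\downarrow,g)$. The numbers $E_\alpha=E[P_\alpha]$ are distinct, and they are the eigenvalues of $K$ on $\mathcal V_L$. The corresponding eigenvectors diagonalize $\mathcal T$, with eigenvalues*
$$\widehat W[P_\alpha]=\frac{4^\Delta\,W[P_\alpha;a]}{2\pi\,\Gamma(1+2z_1)\Gamma(1+2z_2)}.\tag{10}$$

**(iii)** *Evaluate $P_\alpha$ and $K$ at $a=(1+i\epsilon_\uparrow,\,i\epsilon_\downarrow)$, and define weights by $\langle L|(E-K)^{-1}|L\rangle=\sum_\alpha w_\alpha/(E-E_\alpha)$. Then*
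$$\boxed{\;G_\uparrow(i\omega_L)=\frac1{2i\Delta}\left[1+\sum_\alpha w_\alpha\,\frac{W[P_\alpha;\,1+i\epsilon_\uparrow,\,i\epsilon_\downarrow]}{W[1;\,i\epsilon_\uparrow,\,i\epsilon_\downarrow]}\right]\;}\tag{11}$$
*for all real $U,\epsilon_0,h$ and all $\Delta>0$. On the exceptional hypersurface the right side is understood as its limit.*

Statements (i) and (ii) are proved in the appendices. Statement (iii) follows by inserting (ii) into (3). The exceptional parameters are nowhere dense among the physical ones, and $G$ is continuous in the parameters, so the limit exists. The down spin function follows from $h\to-h$.

For $L=0$ there is one term, with $P=1$ and $w=1$. For $L=1$ there are two. With $\Xi=\sqrt{4g^2+r^2s^2}$, they are given by
$$\frac{1+x_1}{1-x_1}=\frac{-2g\pm\Xi}{s^2},\qquad w_\pm=\frac12\pm\frac{rs}{2\Xi}.\tag{12}$$
In zero field one sets $r=1$ and $s=1+i(2\epsilon_0+U)$ in (12).

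### Spectral densities and transport coefficients

In the upper half plane $G^{-1}=\omega-\epsilon_\sigma+i\Delta-\Sigma$ with $\mathrm{Im}\,\Sigma\le0$. Hence $\Delta|G|^2\le-\mathrm{Im}\,G$, and the spectral sum rule places $G$ in the Hardy space $H^2$. Define
$$G_N(\omega)=\sum_{L=0}^NG(i\omega_L)\,\frac{2i\omega_L}{\omega+i\omega_L}\prod_{\substack{m=0\\ m\ne L}}^N\frac{(\omega-i\omega_m)(\omega_L+\omega_m)}{(\omega+i\omega_m)(\omega_L-\omega_m)}.\tag{13}$$

This function interpolates $G$ at $i\omega_0,\ldots,i\omega_N$ and lies in the span of the reproducing kernels at those points. It is therefore the orthogonal projection of $G$ onto that span [15]. Since $\sum1/\omega_L$ diverges, the Blaschke condition shows that the kernels are complete. Thus $G_N\to G$ in mean square on the real axis.

The map $\rho_0\mapsto\max(\rho_0,\delta)^{-l}$ is Lipschitz for $\delta>0$. By dominated convergence in $\delta$,
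$$\mathcal L_{ml}=\lim_{\delta\to0}\lim_{N\to\infty}\int\frac{(-\partial_\omega f_F)\,\omega^m\,d\omega}{\big[\Delta\max(-\mathrm{Im}\,G_N/\pi,\ \delta)\big]^l}\tag{14}$$
whenever the integral defining $\mathcal L_{ml}$ converges absolutely. Equations (11), (13) and (14) determine all four coefficients (1) at any temperature. They also supply $\mathrm{Re}\,G$, which enters the transport time of [1] when non-resonant scattering is included.

### Low temperature results

The following comparison is a check, and is not used in the proof. Take the symmetric model in zero field and let $\Delta\to\infty$ at fixed small $\bar u=U/\pi\Delta$. In our units this is the limit $T\to0$.

In the WKB approximation, a change $\delta V$ of the potential changes $\ln W$ by $\int\delta V\,du/(2\sqrt{\lambda-g\ell})$. In (12) we have $x_1\to\mp1$ and $w_\pm\to\frac12$. Substituting $x=i\tan\theta$ gives, through order $\Delta^{-2}$,
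$$2i\Delta G(i\omega_0)-1=e^{-\chi_e/\Delta},\qquad2i\Delta G(i\omega_1)-1=e^{-3\chi_e/\Delta}\cosh(2\chi_o/\Delta),$$
$$\chi_e\pm\chi_o=\frac12\int_{-\pi/2}^{\pi/2}\frac{e^{\mp i\theta}\,d\theta}{\sqrt{1-\pi^2\bar u^2/4-2i\bar u\theta}}.$$
These are the values implied by the Fermi liquid self-energy
$$\Sigma=(1-\chi_e)\omega-\frac{i\chi_o^2}{2\Delta}\big[\omega^2+(\pi k_BT)^2\big].$$
Expanding the integral gives
$$\chi_e=1+\Big(3-\frac{\pi^2}4\Big)\bar u^2+\Big(105-\frac{45\pi^2}4+\frac{\pi^4}{16}\Big)\bar u^4+\cdots,\qquad\chi_o=\bar u+\Big(15-\frac{3\pi^2}2\Big)\bar u^3+\cdots,$$
in agreement with Yamada's perturbation theory [4].

## Discussion and Conclusions

We have reduced each Matsubara value of the Green's function to a finite algebraic problem and a linear differential equation of second order. The same formula covers the Kondo, mixed valent and empty orbital regimes. Inelastic scattering appears through the spread of the state $|L\rangle$ over several eigenvectors of $K$. At $U=0$ only one weight survives.

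The result has limitations. The number of terms grows with $L$. The real frequency quantities are convergent limits rather than finite expressions, and we have not established a rate for (13). Its alternating coefficients require precise input. We have also not shown that every admissible polynomial is one of the $P_\alpha$, so solutions of (7) should be selected by continuation from $g=0$. No numerical evaluation is reported here. The cases $L=0,1$ are fully explicit and can serve as benchmarks for impurity solvers at any coupling and temperature.

## Appendix A: Bounds on the transfer matrix

Throughout the appendices $L$ is fixed, and $C$ denotes constants that may depend on it.

**Convergence.** The propagator in (2) is $\frac12\mathrm{sgn}\,t$ plus a Fourier series with absolutely summable coefficients. Minors formed from the first part are expectation values of products of operators of norm at most one. Minors formed from the second part obey Gram's inequality. By Laplace expansion, a Wick determinant of size $m$ is at most $C^m$ (compare [16]). The matrix elements of $\mathcal T$ are therefore entire in $U$ and meromorphic in $a$ and $\Delta$.

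**A sea of finite depth.** Define $\mathcal T^{(M)}$ by (2) with the modes $n<-M$ left empty and the prefactor $\mathcal Z_\beta$ unchanged. Take a Fock state $\beta\in\mathcal V_L$, small $a$, and $\Delta>L+1$.

When (2) acts on $\langle\beta|$, only one of $\psi_k,\psi_k^\dagger$ survives for each $k$. Completing the square shifts the fields in the interaction by mutually anticommuting operators, with coefficients $i\sqrt{2i\Delta}/(k+e_k\Delta)$. These coefficients are square summable, uniformly for large $M$. Identify states for different $M$ by which modes differ from $\beta$. The shifts then converge in operator norm as $M\to\infty$, and the propagators converge uniformly. The determinant bound gives
$$\big\|\langle\beta|\mathcal T^{(M)}-\langle\beta|\mathcal T\big\|\to0.\tag{A1}$$

**Large $\Delta$ at fixed $g$.** We show that on $\mathcal V_L$
$$\frac{\langle0|\mathcal T|0\rangle}{\mathcal Z_0}\to1,\qquad\frac{\mathcal T}{\langle0|\mathcal T|0\rangle}=e^{-2L/\Delta}\Big[1-\frac{2K}{3\Delta^3}+o(\Delta^{-3})\Big].\tag{A2}$$
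Use the sea as reference state. Here $U=\pi g/\Delta$, and the constant in the determinant bound is $O(\ln\Delta)$. This proves the first relation and allows us to drop orders $U^4$ and higher.

Each external leg is $O(\Delta^{-1/2})$. The propagator has supremum $O(\ln\Delta)$ and, by Parseval's identity, $L^1$ norm $O(\Delta^{-1/2})$. Integrating along a spanning tree shows that connected diagrams with external legs and two or three vertices are $o(\Delta^{-3})$. Three contributions remain.

- Order $U^0$ is the diagonal matrix $\mathcal Z_\beta/\mathcal Z_0$. It supplies $e^{-2L/\Delta}$ and the cubic term of $K$.
- The Hartree term is $O(\Delta^{-3})$. At that order it is a combination of the net particle numbers of the two spins, which vanish on $\mathcal V_L$.
- The vertex with four legs gives $2g\Delta^{-3}\sum_qJ_{q\uparrow}J_{-q\downarrow}$. The signs $e_k$ on its legs cancel against the factors $-1$ that the $U^0$ term assigns to spectator excitations.

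Together these prove (A2).

## Appendix B: Bethe Ansatz for the transfer matrix

### Finitely many electrons

Take the empty state as reference in (2). Up to normalization, $\mathcal T^{(M)}$ is then a trace over an isolated atom with levels $\epsilon_\sigma-i\Delta$, which absorbs and emits the $\psi$ fermions. The Boltzmann weights of the empty, singly occupied and doubly occupied atom are $e^{\pi U/2}$ times
$$e^{-2\pi iz_1-i\pi s},\qquad e^{i\pi\sigma r},\qquad e^{2\pi iz_2+i\pi s}.$$

Let $\Psi$ have the wavefunction $\sum_\pi A(k_\pi)e^{-i\sum_jk_{\pi_j}t_j}$ for $t_1<\dots<t_N$. For down spins at positions $y_1<y_2<\cdots$, take
$$A(k_\pi)=\mathrm{sgn}\,\pi\sum_{{\rm perms\ of\ }\Lambda}\ \prod_{l<m}\frac{\Lambda_m-\Lambda_l+2\gamma}{\Lambda_m-\Lambda_l}\prod_l\Big[\prod_{j<y_l}(k_{\pi_j}^2-\Lambda_l+\gamma)\prod_{j>y_l}(k_{\pi_j}^2-\Lambda_l-\gamma)\Big].$$
This is the Gaudin–Yang amplitude with $k^2$ in place of $k$, as in [3]. Put
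$$Q(z)=\prod_j(k_j+z),\qquad\varphi(z^2)=Q(z)Q(-z),\qquad R(y)=\prod_l(\Lambda_l-y).$$
We use three standard properties of $A$ [17].

First, under exchange of adjacent momenta $k_1,k_2$, the triplet part of $A$ is odd. The singlet part is $k_2^2-k_1^2-2\gamma$ times an odd function.

Second, $\Psi$ has the boundary conditions of the modes $k=n+a_\sigma$ provided that
$$R(k_j^2-\gamma)+e^{2\pi i(k_j-a_\uparrow)}R(k_j^2+\gamma)=0\tag{B1}$$
and that
$$\Theta(\lambda)=\frac{e^{i\pi r}\varphi(\lambda+\gamma)R(\lambda-2\gamma)+e^{-i\pi r}\varphi(\lambda-\gamma)R(\lambda+2\gamma)}{R(\lambda)}\quad\text{has no poles.}\tag{B2}$$

Third, $A$ is then an eigenvector, with eigenvalue $\Theta(\lambda)$, of the XXX transfer matrix with twist $e^{i\pi\sigma r}$ and factors $k_j^2-z_1^2-2\gamma\mathsf X_{0j}$. Here $\mathsf X$ exchanges two spins.

We claim that $\Psi$ is an eigenvector of the atomic trace, with eigenvalue
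$$\mathcal F=e^{\pi U/2}\,\frac{e^{-2\pi iz_1-i\pi s}\varphi(z_2^2)+\Theta(\lambda)+e^{2\pi iz_2+i\pi s}\varphi(z_1^2)}{Q(z_1)Q(z_2)}.\tag{B3}$$

*Decomposition into blocks.* Each incoming electron either passes the atom or is absorbed. Fix the times of the outgoing electrons. Between two consecutive such times the atom only absorbs. Integration over the absorption times in an interval of length $t$ gives
$$\sum_me^{i\xi_mt}\prod_{l\ne m}\frac i{\xi_l-\xi_m}.$$
The indices run over the atomic states visited. The number $\xi$ is the incoming momentum accumulated so far, plus $0$, $z_1$ or $z_1+z_2$ for charge $0$, $1$ or $2$. We take $\Delta$ generic, so that no denominator vanishes.

Call $m$ the marked state of the interval. The trace is then a sum of cyclic products of blocks. Each block leads from one marked state to the next and contains one outgoing electron. The exponentials depend only on the set of momenta in each block. By the periodicity of $\Psi$, any chosen block may be placed away from the time origin.

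Represent the atom by Grassmann generators. Let $\theta_j$ carry the spin of incoming electron $j$, and $\theta_0$ the initial atomic spin. Let $\delta_j$ require the outgoing spin to equal spin $j$. The rules are as follows.

- Absorption is right multiplication by $\theta_j$.
- Emission is $-2\Delta$ times the left derivative.
- Passing is $(-1)^{\rm charge}\delta_j$.
- Each unmarked state contributes $1/(\xi_l-\xi_m)$.

*Blocks that conserve the charge.* For charge $0$, $1$ and $2$ these are
$$\frac{k-z_2}{k+z_1},\qquad-\frac{k^2-z_1^2-2\gamma\mathsf X}{(k+z_1)(k+z_2)},\qquad\frac{k-z_1}{k+z_2}.$$
The signs in the middle case cancel when the odd atomic state is moved back through the outgoing electrons. With the Boltzmann weights, these blocks give (B3). Every other cyclic product contains a block that raises the charge. We show that each such block vanishes when summed over the order of its momenta.

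*Blocks $0\to1$ and $1\to2$.* These are, respectively,
$$-\frac{\delta_1\theta_2}{k_2+z_1}-\frac{\delta_2\theta_1}{k_1+z_1}+\frac{2\Delta\,\delta_1\theta_2}{(k_1+z_1)(k_2+z_1)}-\frac{2\Delta(\delta_1\theta_2-\delta_2\theta_1)}{(k_1+z_1)(k_1+k_2+2\Delta)},$$
$$\frac{\delta_1\theta_0\theta_2}{k_2+z_2}+\frac{\delta_2\theta_0\theta_1}{k_1+z_2}+\frac{2\Delta(\delta_0\theta_1-\delta_1\theta_0)\theta_2}{(k_1+z_2)(k_2+z_2)}-\frac{2\Delta\,\delta_0\theta_1\theta_2}{(k_2+z_2)(k_1+k_2+2\Delta)}.$$
Use the identity $\delta_0\theta_1\theta_2-\delta_1\theta_0\theta_2+\delta_2\theta_0\theta_1=0$. On the triplet, each block is symmetric in $k_1,k_2$. On the singlet, each is $k_2^2-k_1^2+2\gamma$ times a symmetric function. In both cases the product with $A$ is odd, so the sum vanishes.

*Block $0\to2$.* With $p=k_1+k_2+k_3$, its five terms combine to
$$\frac1{(k_1+z_1)(k_3+z_2)}\Big[\frac{(p+z_1)\,\delta_1\theta_2\theta_3}{k_2+k_3+2\Delta}+\frac{(p+z_2)\,\delta_3\theta_1\theta_2}{k_1+k_2+2\Delta}\Big].$$
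By spin symmetry it suffices to treat one down spin among the three. The roots used below satisfy $k_i^2-k_j^2\ne2\gamma$. The solutions of the exchange relations then form a space of dimension three, spanned by the three-electron amplitudes with one arbitrary $\Lambda$. On these amplitudes the two spin structures give, up to a common factor,
$$(k_1^2-\Lambda+\gamma)(k_3^2-k_2^2-2\gamma)\qquad\text{and}\qquad(k_3^2-\Lambda-\gamma)(k_2^2-k_1^2-2\gamma).$$

Antisymmetrize the first term, beginning with $k_2,k_3$. The result is $(p+z_1)\prod_{i<j}(k_j-k_i)/\prod_i(k_i+z_2)$ times the second divided difference of
$$(k^2-\Lambda+\gamma)(p-k+z_2-z_1)\frac{k+z_2}{k+z_1}.$$
The polynomial part, $-k^3+pk^2+\cdots$, contributes zero. The pole gives the total
$$(z_2-z_1)\,\frac{(\lambda-\Lambda)(p+z_1)(p+z_2)\prod_{i<j}(k_j-k_i)}{\prod_i(k_i+z_1)(k_i+z_2)}.$$
The second term gives the same expression with $z_1\leftrightarrow z_2$. The two cancel, which proves (B3).

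### The roots at small $g$

Let $\Omega$ be the connected set of $a$ for which none of $s,r,2a_\uparrow,2a_\downarrow$ is an integer. Fix a Fock state $\alpha\in\mathcal V_L$, and let $k_j^0=n_j+a_{\sigma_j}$ be its occupied modes in a sea of depth $M\le\infty$. Associate one $\Lambda_l$ with each down spin, and write
$$k_j=k_j^0+\eta_j,\qquad\Lambda_l=k_l^2+i\gamma\cot\pi(r+\zeta_l).$$
With $\vartheta(y)=\ln[(y+\gamma)/(y-\gamma)]$, equations (B1) and (B2) become
$$2\pi i\zeta_l=\sum_{m\ne l}\vartheta\Big(\frac{\Lambda_m-\Lambda_l}2\Big)-\sum_{j\ne l}\vartheta(k_j^2-\Lambda_l),\qquad-2\pi i(\eta_j+\zeta_j)=\sum_{l\ne j}\vartheta(k_j^2-\Lambda_l),\tag{B4}$$
where $\zeta_j=0$ for up spins.

For $a$ in a compact subset of $\Omega$ and $(\eta,\zeta)$ in a small ball of $\ell^\infty$, distinct modes satisfy
$$|k_j^2-k_l^2|\ge C^{-1}(1+|n_j-n_l|)(1+|n_j+n_l|).$$
The right sides of (B4) are thus analytic and $O(g)$ on the ball, uniformly in $M$. By Cauchy's estimate, they define a contraction on the ball of half the radius when $g$ is small. There is a unique small solution, analytic in $(a,g)$. By dominated convergence and uniqueness, each root tends to its $M=\infty$ value.

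Expanding (B4) gives $\eta_j=-g\sum_l(k_j^2-k_l^2)^{-1}+O(g^2/n_j^2)$, where $l$ runs over the opposite spin. Hence
$$\sum_j\big[k_j^2-(k_j^0)^2\big]=-2g\sum_{j\uparrow,\,l\downarrow}\frac1{k_j+k_l}+O(g^2M)=O(gM).\tag{B5}$$
At $g=0$, $\Psi$ is a nonzero multiple of $\alpha$. It is therefore nonzero for every finite $M$, except at countably many $g$. Its total momentum is quantized, and so equals that of $\alpha$.

### The infinite sea

Take real $0<a_\downarrow<a_\uparrow<\frac18$ and small $g>0$, and normalize $\Psi$. We show that its projection on $\mathcal V_L$ stays away from zero as $M\to\infty$.

The wavefunction is continuous, and its gradient jumps only where opposite spins meet. Let $I$ be the jump of $\partial_t\Psi$ as an up spin at $t$ crosses a down spin at $t'$. The exchange relation gives $i(\partial_t+\partial_{t'})I=-2\pi g\Psi$. The function $I$ is continuous where a third electron is crossed, since only two kink hyperplanes meet there and they do so transversally. Integration by parts then gives
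$$\Big\langle\sum_kk^2\psi_k^\dagger\psi_k\Big\rangle=\sum_jk_j^2+2g\sum_{p\in s+\mathbb Z}\frac{\|B_p\Psi\|^2}p,\qquad B_p=\sum_k\psi_{p-k,\downarrow}\psi_{k\uparrow}.\tag{B6}$$

Let $D=\sum n(n+M+2a_\sigma)\psi^\dagger_{n\sigma}\psi_{n\sigma}$, minus its value in the finite sea. Every particle and every hole contributes positively to $D$. For $p>0$, each term of $B_p$ removes a particle with $k\ge p/2$. By the Cauchy–Schwarz inequality,
$$\|B_p\Psi\|^2\le\Big(\sum_{k\ge p/2}\|\psi_k\Psi\|\Big)^2\le\frac{C\langle D\rangle}{1+p}.$$
The terms with $p<0$ in (B6) are not positive. At fixed particle numbers and momentum, $D$ differs from $\sum k^2\psi_k^\dagger\psi_k$ by a constant, and its value in $\alpha$ is $LM+O(1)$. Thus (B5) and (B6) imply
$$\langle D\rangle/M\le L+Cg+o(1).$$

Consider a Fock state with the particle numbers and momentum of $\alpha$, and with $D\le(L+1)M$. It has a bounded number of excitations, all within a bounded distance of the two ends of the sea. For large $M$, its momentum forbids any net transfer of charge between the ends. The momentum also requires $L_{\rm top}-L_{\rm bottom}=L$, where these are the sums of the distances of the excitations from each end.

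Since $D\ge ML_{\rm top}-O(1)$, either the state lies in $\mathcal V_L$ or $D/M\ge L+1-o(1)$. The weight of $\Psi$ outside $\mathcal V_L$ is therefore at most $Cg+o(1)$.

For small $g$, a subsequence of the projections converges to a nonzero vector in $\mathcal V_L$. This vector does not depend on $\Delta$. By (A1) it is an eigenvector of $\mathcal T$.

To find the eigenvalue, multiply (B3) by $\mathcal Z_0$ and divide by the $U=0$ value of the trace in the finite sea,
$$4\prod_\sigma\cos\pi(\Delta+a_\sigma)\prod_{\rm sea}\frac{k-\Delta}{k+\Delta}.$$
The sum $\sum_j(1/k_j-1/k_j^0)$ converges. The product and reflection formulae for the Gamma function then give
$$\mathcal T_\alpha=c_1e^{c_2\Delta}\,\mathcal F,\tag{B7}$$
with $c_1,c_2$ independent of $\Delta$ at fixed $g$. Now $\mathcal F$ is formed with $Q=\prod(1+z/k_j)e^{-z/k_j}$ and $R=\prod(1-y/\Lambda_l)$.

At $g=0$ the $\mathcal T_\alpha$ reduce to the $\mathcal Z_\alpha$, which are distinct functions of $\Delta$. For small $g$ we have therefore found a basis of $\mathcal V_L$. The matrices $\mathcal T$ with equal $g$ commute, and (B7) is their spectrum. Both statements extend analytically to every $a\in\Omega$ and sufficiently small complex $g$.

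## Appendix C: Derivation of the Wronskian formula

### The polynomials at $g=0$

Let $a\in\Omega$. The functions (9) solve (5) for $g=0$, $P=1$ and $\lambda=k^2$, and these values of $\lambda$ are distinct.

At each of $x=\pm1$, half of the functions have each exponent. Their Wronskian has a pole of order exactly $\nu^2/4$ there, because its leading coefficient is a nonzero multiple of two Vandermonde determinants in $k^2$. At infinity the functions behave as the distinct powers $x^{ek-1/2}$, with $\sum ek=L$. So $P^0_\alpha$ is a polynomial of degree $L$ with $P_\alpha^0(\pm1)\ne0$. Crum's formula expresses all solutions of the new equation as ratios of Wronskians, so $P_\alpha^0$ is admissible.

No zero of $P_\alpha^0$ is independent of $a$. To see this, fix $x\neq\pm1$ and let $(s,r)$ grow in a generic direction. The four prefactors in (9) have distinct large logarithmic derivatives. Within each of the four families, the Jacobi polynomials approach multiples of distinct powers of one linear function. The leading term of the Wronskian is the product of the four family Wronskians and of powers of differences of those derivatives, which is nonzero.

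The zeros are thus nonconstant algebraic functions of $a$. We can choose $a^*\in\Omega$, with $|\mathrm{Re}\,s|,|\mathrm{Re}\,r|<\frac12$, such that no $P_\alpha^0$ vanishes on $[-1,1]$ or on the imaginary axis. Until the last subsection, $P$ is any admissible polynomial with $(P,a,g)$ close to $(P^0_\alpha,a^*,0)$.

### Functional relations

Let $\chi\sim(1-x)^{-s/2}$ at $x=1$ and $\phi_\sigma\sim(1+x)^{-\sigma r/2}$ at $x=-1$ be the solutions of (5) with no admixture of the other exponent. They are entire in $\lambda$. Put $R_\sigma(\lambda)=[\chi,\phi_\sigma]$, and note that $[\phi_\downarrow,\phi_\uparrow]=-2r$.

Consider also the *exterior* equation on $\mathbb C\setminus[-1,1]$, in which $\lambda-g\ell$ is replaced by $z^2-g\ln[(x+1)/(x-1)]$. It coincides with (5) for $\lambda=z^2+\gamma$ in the upper half plane, and for $\lambda=z^2-\gamma$ in the lower half plane. On $\mathbb C\setminus(-\infty,1]$ it has the solutions
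$$X\sim(x-1)^{-s/2}\quad(x\to1),\qquad F_z=\frac{x^{-1/2-z}}{\Gamma(1+2z)}\big(1+O(1/x)\big)\quad(x\to\infty).$$
Both are entire in $z$. Define $Q(z)=[X,F_{-z}]$ and $\varphi(z^2)=Q(z)Q(-z)$.

Let $\mathsf M$ denote counterclockwise continuation around a large circle. From $\mathsf MF_z=-e^{-2\pi iz}F_z$ and $[F_z,F_{-z}]=-\pi^{-1}\sin2\pi z$, we obtain
$$(\mathsf M^{\pm1}+e^{\pm2\pi iz})X=\mp2\pi i\,Q(z)F_z.$$
Let $X_1=\mathsf M^{-1}X$ in the upper half plane at $z=z_1$. Let $X_2=\mathsf MX$ in the lower half plane at $z=z_2$. Both solve (5) with the same $\lambda$, and
$$2\pi iQ(z_1)F_{z_1}=X_1+e^{-2\pi iz_1-i\pi s/2}\chi,\qquad-2\pi iQ(z_2)F_{z_2}=X_2+e^{2\pi iz_2+i\pi s/2}\chi.\tag{C1}$$
Each $X_i$ is the continuation of $X$ from the opposite half plane across $(-\infty,-1)$. Continuing $\phi_\sigma$ across the same cut gives
$$[X_{1,2},\phi_\sigma]=e^{\pm i\pi(s/2-\sigma r)}R_\sigma(\lambda\mp2\gamma).\tag{C2}$$

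Four consequences follow. First, the bracket of (C1) with $\phi_\sigma$ shows that
$$Q(-k)=0\ \Longrightarrow\ R_\sigma(k^2-\gamma)+e^{2\pi i(k-a_{-\sigma})}R_\sigma(k^2+\gamma)=0.\tag{C3}$$
For $R=R_\downarrow$ this is (B1).

Second, (C1) gives $[\chi,X_{1,2}]=\pm2\pi ie^{\pm i\pi s/2}\varphi(z_{1,2}^2)$. The Plücker identity for $X_1,X_2,\chi,\phi_\downarrow$ then gives $[X_1,X_2]=-2\pi i\,\Theta(\lambda)$, with $\Theta$ formed from $\varphi$ and $R_\downarrow$. Thus $\Theta$ is entire, which is (B2).

Third, the Plücker identity for $\chi,X_1,\phi_\downarrow,\phi_\uparrow$ gives
$$4\pi ir\,\varphi(y)=e^{i\pi r}R_\downarrow(y-\gamma)R_\uparrow(y+\gamma)-e^{-i\pi r}R_\downarrow(y+\gamma)R_\uparrow(y-\gamma).\tag{C4}$$

Fourth, take the bracket of the two equations (C1), and use $f_{1,2}=e^{\pm i\pi(1+2z_{1,2})/4}\,\Gamma(1+2z_{1,2})F_{z_{1,2}}$. This gives
$$\widehat W=\frac{4^\Delta}{4\pi^2}\,\mathcal F,\tag{C5}$$
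where $\mathcal F$ is the expression (B3) formed from the present $Q$ and $R_\downarrow$.

### Identification of the roots

For $g=0$ and $P=1$, Gauss's connection formulae give, up to factors without zeros,
$$Q=\prod_\sigma\frac1{\Gamma(\frac12-a_\sigma-z)},\qquad R_\sigma(z^2)=\frac1{\Gamma(\frac12-a_\sigma+z)\Gamma(\frac12-a_\sigma-z)}.$$
Up to constants, the Crum transformation acts as follows.

- It multiplies brackets by $\prod(z^2-k^2)$, over all the functions (9).
- It multiplies the normalization of $F_{-z}$ by $\prod(z-ek)$.
- It multiplies the normalization of $\chi$ or $\phi_\sigma$ by $\prod(z^2-k^2)$, over those functions (9) that share its exponent.

Thus $Q$ acquires the factor $\prod_{\rm particles}(z+k)/\prod_{\rm holes}(z+k)$. Similarly, $R_\sigma$ gains the zeros $k^2$ of the particles of spin $\sigma$ and loses those of the holes. For $P=P_\alpha^0$, the zeros of $Q$ are therefore the $-k_j^0$, and those of $R_\sigma$ are the $(k_j^0)^2$ of spin $\sigma$.

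For nearby $(P,a,g)$, any fixed finite number of zeros move only slightly. To control the others, put $x=\cos\theta$. The potential is $(s^2-\frac14)/\theta^2+(r^2-\frac14)/(\pi-\theta)^2$ plus a uniformly integrable function. Iterate the Volterra equations about the Bessel solutions at the two ends. Their kernels are bounded by $Ce^{|\mathrm{Im}\,z||\theta-\theta'|}/|z|$. Uniformly in the parameters, this gives
$$R_\sigma(z^2)=C_\sigma z^{2a_\sigma}\big[\cos\pi(z+a_\sigma)+O(e^{\pi|\mathrm{Im}\,z|}/|z|)\big],\qquad\mathrm{Re}\,z\ge0 .$$
By (C4), $\varphi$ has the analogous form with the product of the two cosines. Rouché's theorem shows that the large zeros of $R_\sigma$ and $\varphi$ are simple, with square roots uniformly close to the corresponding $\pm k_j^0$.

We must still decide which sign gives a zero of $Q$. Use (C3) with $\sigma$ opposite to the spin of $j$. The ratio of the two values of $R_\sigma$ tends to one, so $e^{2\pi i(k-a_{\sigma_j})}\to-1$. Since $2a_{\sigma_j}\notin\mathbb Z$, this selects $k\approx k_j^0$.

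All the $\eta_j$ are therefore uniformly small. If $g\neq0$, equation (B1) for the down spins shows that the $\zeta_l$ are small too. The roots are then the unique small solution of (B4). If $g=0$, equation (C3) gives $k_j=k_j^0$ directly, and (B3) does not involve $R$.

### Normalization

At large $u$, write the potential in (6) as $z^2+\sum_{l\ge1}V^{(l)}e^{-lu}$, where $|V^{(l)}|\le C^l$. The solution $F_z$ corresponds to the series $e^{-zu}\sum_mb_me^{-mu}$, with $b_0=1$ and
$$m(m+2z)\,b_m=\sum_{l=1}^mV^{(l)}b_{m-l}.\tag{C6}$$
Outside small discs around the poles in $z$, this gives $|b_m|\le C^m$. Also $X=O(e^{C|z|})$ at a fixed point. By the maximum principle $Q$ has order at most one. Hadamard's theorem identifies it with the product used in (B7), up to a constant and a factor $e^{bz}$. The function $R_\downarrow$ has order $\frac12$ and equals its product up to a constant.

Equations (B7) and (C5) now show that $\widehat W/\mathcal T_\alpha$ is a constant times an exponential in $\Delta$. Let $\Delta\to\infty$ at fixed $g$. The function $\mathsf V=V_0+v-g\ell$ is smooth on the real $u$ axis and approaches its limits exponentially. The Riccati expansion of the decaying solution is
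$$-\frac{y_u}y=\sqrt\lambda+\frac{\mathsf V}{2\sqrt\lambda}+\frac{\mathsf V_u}{4\lambda}+\frac{\mathsf V_{uu}-\mathsf V^2}{8\lambda^{3/2}}+\cdots.$$
Integrating it gives $W\sim2\Delta\,4^\Delta$, so $\widehat W/\mathcal Z_0\to1$ by the duplication formula. By (A2), $\mathcal T_\alpha/\mathcal Z_0\to1$ as well. Hence
$$\widehat W[P]=\mathcal T_\alpha.$$

Since $\int v\,du=-4L$, the same expansion gives
$$\ln\frac{W[P]}{W[1]}=-\frac{2L}\Delta-\frac{2E[P]}{3\Delta^3}+o(\Delta^{-3}).$$
Comparison with (A2), using the case $L=0$ for the denominator, shows that $E[P]$ is the eigenvalue of $K$ on the same eigenvector.

### Uniqueness and existence of the polynomial

*Uniqueness.* The equality $\widehat W=\mathcal T_\alpha$ fixes $b$, so $(\alpha,a,g)$ determines $Q$ up to a constant. The residue of (C6) at $z=-m/2$ shows that $F_{-m/2}$ is proportional to $F_{m/2}$. Up to a nonzero numerical factor, the coefficient is $V^{(m)}$ plus a polynomial in the lower $V^{(l)}$. This coefficient equals $Q(m/2)/Q(-m/2)$, whose denominator is nonzero because $2k_j\notin\mathbb Z$. So $Q$ determines every $V^{(m)}$, and hence $P$.

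*Existence.* We must allow $P_\alpha^0$ to have multiple zeros. For $P$ with simple zeros, let $Y_P$ be the polynomial of degree less than $L$ whose value at each $x_i$ is the right side of (7). Let $\mathcal Y\subset\mathbb C^{2L}$ be the closure of the set of pairs $(P,Y_P)$. It is an irreducible variety of dimension $L$.

Let $\Phi(x)$ be the rational function on the left of (7), and set
$$\mathcal X=\{(P,a,g):\ P(\pm1)\neq0,\ (P,\ \Phi\bmod P)\in\mathcal Y\}.$$
This is the inverse image of a variety of codimension $L$ under a map between smooth varieties. Every component therefore has dimension at least three.

Every point of $\mathcal X$ is admissible. It is a limit of polynomials $P'$ with simple zeros that satisfy (7) after a vanishingly small polynomial change of the potential. For these, $P'f$ is holomorphic in fixed small discs around the zeros of $P$. It converges on their boundaries, and so the limiting solutions are meromorphic.

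The point $(P^0_\alpha,a^*,0)$ lies in $\mathcal X$. In each disc, perturb the functions (9) one at a time to generic nearby solutions with the same $\lambda$. Each step multiplies the previous Wronskian by a generic solution of the previously transformed equation. That solution has simple poles at the old zeros and only simple zeros elsewhere. By induction the final Wronskian has simple zeros. These satisfy (7) with $\Phi$ changed by a holomorphic function that tends to zero. The remainder of that function modulo the perturbed polynomial also tends to zero, as required.

Near this point, the projection of $\mathcal X$ to $(a,g)$ is injective by uniqueness. Since $\dim\mathcal X\ge3$, the projection is open and has an analytic inverse. The inverse is algebraic because $\mathcal X$ is. This proves (i).

## Appendix D: Non-degeneracy of the spectrum of $K$

The eigenvectors found above are analytic in $g$ and reduce to Fock states at $g=0$. The interaction in (4) moves an up spin from $m-q/2$ to $m+q/2$, and a down spin from $m'+q/2$ to $m'-q/2$. This changes $\sum k^3$ by $3q(m+m'+s)(m-m'+r)$, which is nonzero in $\Omega$. The coefficient of $g^2$ in $E_\alpha$ is therefore
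$$-3\sum_{m,m'}\frac{\mathcal C_\alpha(m,m')}{(m+m'+s)(m-m'+r)},\qquad\mathcal C_\alpha(m,m')=\sum_{q\ \rm allowed}\frac1q .$$
The fractions are linearly independent functions of $(s,r)$. It suffices to show that $\mathcal C_\alpha$ determines $\alpha$.

Moves with $q>0$ lower a down spin. If the down spins form the sea, there are no such moves and $\mathcal C_\alpha\le0$ everywhere. Otherwise there is a unique longest lowering move, of length $q_0$ and midpoint $m_0'$. Let $n_+$ be the highest occupied up spin mode. The largest $m$ with $\mathcal C_\alpha\ne0$ is $n_++q_0/2$, and there the only nonzero value is $1/q_0$, at $m'=m_0'$. This determines $n_+$, $q_0$ and $m_0'$.

Now examine $m=n_++q/2$ for $q=q_0-1,\ldots,1$ in turn. Only moves of lengths $q,q+2,\ldots$ contribute. All terms are known from earlier steps, except possibly two:

- a term $1/q$, present if a down spin can be lowered by $q$ about $m'$;
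- at $m'=m_0'$, a term $1/q_0$, present if $q_0-q$ is even and the up spin mode $n_+-(q_0-q)/2$ is occupied.

The four possible sums are distinct, so both terms can be read off. We recover all the lowering moves of the down spins, and hence their configuration. The up spins follow by symmetry.

The $E_\alpha$ are thus distinct functions. On an open set of $(a,g)$ and for large $\Delta$, we have established
$$\det(E-K)=\prod_\alpha\big(E-E[P_\alpha]\big),\qquad\mathcal T=\sum_\alpha\widehat W[P_\alpha]\,\mathop{\rm Res}_{E=E_\alpha}(E-K)^{-1}.$$
Remove an algebraic hypersurface that contains the poles and branch points of the $P_\alpha$, the zeros of $P_\alpha(\pm1)$, and the zeros of the discriminant of $K$. Along any path in its connected complement, $P_\alpha$ stays in $\mathcal X$ and so remains admissible. Both identities continue analytically along the path, and then in $\Delta$ to all $\Delta>0$. This proves (ii).
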